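\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathbb{V}\mathrm{ar}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}

\title{Temperature chaos for the O'Connell-Yor polymer\\ and for Gaussian polymers in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fisher and Huse predicted that directed polymers are chaotic in temperature. Two paths of length $n$, sampled in the same environment at inverse temperatures $\beta$ and $\beta'$, should have negligible overlap once $|\beta-\beta'|\gg n^{\chi-1/2}$, where $\chi$ is the fluctuation exponent of the free energy.

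We prove this, up to a factor $n^\epsilon$, for the O'Connell-Yor polymer, where $\chi=1/3$: the expected overlap is at most $Cn^{5/6+\epsilon}/|\beta-\beta'|$. We also prove chaos between any two distinct temperatures for the lattice polymer in a Gaussian environment, in every dimension. The proofs use Gaussian integration by parts along vector fields that preserve the free energy at one of the two temperatures.
\end{abstract}

\section{Introduction}
Let $B_1,\dots,B_n$ be independent Brownian motions. A path $\gamma$ of the semi-discrete polymer of O'Connell and Yor \cite{OY} is given by its jump times $0=s_0<s_1<\dots<s_n=t$. It occupies level $j$ during $I_j=[s_{j-1},s_j)$, and we write $\gamma(s)=j$ for $s\in I_j$. The energy, partition function and free energy are
\[
\cE(\gamma)=\sum_{j=1}^n\big(B_j(s_j)-B_j(s_{j-1})\big),\qquad
Z_{n,t}(\beta)=\int e^{\beta\cE(\gamma)}\,\dd s_1\cdots\dd s_{n-1},\qquad
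F_\beta=\frac1\beta\log Z_{n,t}(\beta).
\]
We take $t=n$, since Brownian scaling reduces any other fixed aspect ratio to this one. We keep the letter $t$ to distinguish time from level.

At a single temperature the model is well understood. Moriarty and O'Connell \cite{MO} computed the limiting free energy. Sepp\"al\"ainen and Valk\'o \cite{SV} obtained the fluctuation exponent $\chi=1/3$. Noack and Sosoe \cite{NS} used Gaussian integration by parts and convexity to bound all central moments of the stationary free energy on the scale $n^{1/3+\epsilon}$. Landon and Sosoe then proved tail bounds on the scale $n^{1/3}$ for the point-to-point model, which give the following estimate.

\begin{proposition}[\cite{LS}]\label{prop: LS}
For each $\delta>0$ there is a constant $C$ such that $\Var(\log Z_{n,t}(1))\le Cn^{2/3}$ whenever $\delta n\le t\le n/\delta$.
\end{proposition}

This paper concerns two temperatures in one environment, a situation to which the exact formulas for the model do not apply. Fisher and Huse \cite{FH} argued as follows. The derivative $\partial_\beta F_\beta$ is $-\beta^{-2}$ times the entropy of the polymer measure. The entropy is a sum of local contributions along the path, so it should fluctuate on the scale $n^{1/2}$. Competing paths differ in free energy by only $n^{\chi}$. A change of $\beta$ much larger than $n^{\chi-1/2}$ should therefore move the polymer to a different location. In $1+1$ dimensions the predicted threshold is $n^{-1/6}$; see also Sales and Yoshino \cite{SY}. The phenomenon is called \emph{temperature chaos}, and was first proposed for spin glasses \cite{BM}.

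The rigorous theory of chaos deals mostly with perturbations of the disorder. Chatterjee \cite{Ch} showed that disorder chaos is equivalent to a sublinear variance bound, and Ganguly and Hammond \cite{GH} located its onset in Brownian last passage percolation. These arguments use the fresh randomness added by the perturbation, and a change of temperature adds none. Temperature chaos has been proved for certain mean-field spin glasses \cite{CP,P,BSZ}. For polymers, the closest work we know of is the recent preprint of Ganguly, Ginsburg and Himwich \cite{GGH}. As we understand it, it concerns the decorrelation of the free energies of the continuum polymer at widely separated temperatures. We know of no earlier proof that two localized polymers at fixed distinct temperatures have negligible overlap.

\subsection{Main results}
Let $P_\beta$ be the quenched measure, with density $e^{\beta\cE}/Z_{n,t}(\beta)$. We write $E_{\beta,\beta'}$ for the quenched expectation over independent paths $\gamma\sim P_\beta$ and $\gamma'\sim P_{\beta'}$ in the same environment, and $\E_{\beta,\beta'}=\E E_{\beta,\beta'}$ for the annealed expectation. The \emph{overlap} is
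\[
\cO=\int_0^t\one\{\gamma(s)=\gamma'(s)\}\,\dd s.
\]
At equal temperatures it is macroscopic. Indeed, integration by parts gives $\E_{\beta,\beta}[\cO]=t-\beta^{-1}\partial_\beta\E\log Z_{n,t}(\beta)$, so \cite{MO} and convexity give
\[
\frac1n\E_{\beta,\beta}[\cO]\to 1-2\theta+\frac{2}{\psi_1(\theta)}>0,
\]
where $\psi_1$ is the trigamma function and $\psi_1(\theta)=\beta^2$. Fix $0<\beta_0<\beta_1<\infty$.

\begin{theorem}\label{thm: OY}
For every $\epsilon>0$ there is a constant $C=C(\epsilon,\beta_0,\beta_1)$ such that, for all $n$ and all distinct $\beta,\beta'\in[\beta_0,\beta_1]$, the O'Connell-Yor polymer satisfies
\[
\frac1n\E_{\beta,\beta'}[\cO]\le \frac{C\,n^{-1/6+\epsilon}}{|\beta-\beta'|}.
\]
\end{theorem}

The method does not depend on integrability. Let $d\ge1$, and consider nearest-neighbor paths $\gamma_0=0,\gamma_1,\dots,\gamma_n$ in $\Z^d$ with a free endpoint. In the \emph{site model}, $\cE(\gamma)$ is the sum of independent standard Gaussian weights attached to the space-time sites $(k,\gamma_k)$, $1\le k\le n$. In the \emph{bond model}, the weights are attached to the space-time bonds. We set $Z_n=\sum_\gamma e^{\beta\cE(\gamma)}$, define $F_\beta$ and $P_\beta$ as before, and let $\cO=\#\{1\le k\le n:\gamma_k=\gamma'_k\}$. The site model is the standard directed polymer. Its overlap at equal temperatures is of order $n$ for all $\beta>0$ if $d\le2$, and for large $\beta$ if $d\ge3$; see \cite{Co}.

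\begin{theorem}\label{thm: lattice}
Let $d\ge1$.
\begin{enumerate}
\item[(a)] In the site model and in the bond model, $n^{-1}\E_{\beta,\beta'}[\cO]\to0$ for all distinct $\beta,\beta'>0$.
\item[(b)] In the bond model, the same holds for $n$-dependent $\beta,\beta'\in[\beta_0,\beta_1]$, provided
\[
\frac{\Var(F_\beta-F_{\beta'})}{n(\beta-\beta')^2}\to0.
\]
This condition is satisfied if $|\beta-\beta'|\sqrt{\log n}\to\infty$.
\item[(c)] In the bond model, suppose that $\liminf n^{-1}\E_{\beta,\beta}[\cO]>0$, as is the case for $\beta>\sqrt{2\log(2d)}$. Then the entropy of $P_\beta$ has variance at least $cn$ for large $n$, although $\Var(F_\beta)=o(n)$.
\end{enumerate}
\end{theorem}

By part (b), any bound $\Var(F_\beta)\le Cn^{2\chi}$ on $[\beta_0,\beta_1]$ yields chaos for $|\beta-\beta'|\gg n^{\chi-1/2}$. This is the relation of Fisher and Huse. Part (c) confirms the anomalously large entropy fluctuations on which their argument rests.

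Our results establish the chaotic side of the prediction. We do not prove the converse, that the overlap stays macroscopic for $|\beta-\beta'|\ll n^{-1/6}$. Nor do we prove that the two free energies become independent.

\subsection{Outline of paper}
Section \ref{sec: basics} sets up notation and proves a priori bounds on jump rates and holding times.

Section \ref{sec: IBP} contains the main inequality. If $\Omega$ is antisymmetric, the vector field $v=\Omega DF_\beta$ preserves $F_\beta$. Because $F_\beta$ is convex, the largest term in the variance of the Gaussian divergence of $v$ is negative and can be dropped. The mean derivative of $F_{\beta'}$ along $v$, which we call a \emph{bracket}, is then at most of order $n^{1/2+\chi}$. On the other hand, a suitable sum of brackets equals $\beta-\beta'$ times the number of times the paths separate. We first show this in the bond model, where the computation is short.

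Section \ref{sec: formula} derives the corresponding formula for the O'Connell-Yor polymer. Section \ref{sec: estimates} estimates its terms and proves Theorem \ref{thm: OY}. Theorem \ref{thm: lattice} is proved in Section \ref{sec: lattice}.

\section{Preliminaries and notation}\label{sec: basics}
Throughout, $\beta,\beta'\in[\beta_0,\beta_1]$ and $n$ is large. Constants $c,C$ may depend on $\beta_0,\beta_1,d$ and $\epsilon$. A prime marks a quantity computed at $\beta'$. We set
\[
\sigma^2=\Var(F_\beta-F_{\beta'}).
\]

\subsection{Derivatives of the free energy}
In each model the environment is a white noise $\omega$ on $\cH=L^2(\mathsf X)$. For the O'Connell-Yor polymer, $\mathsf X=\{1,\dots,n\}\times[0,t+1]$. On the lattice, $\mathsf X$ is a sufficiently large finite set of sites or bonds. We identify a path with a subset of $\mathsf X$, so that $\cE(\gamma)=\omega(\one_\gamma)$.

Let $D$ be the Malliavin derivative, which on the lattice is the gradient. The first two derivatives $p=DF_\beta$ and $H=D^2F_\beta$ are
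\[
p(y)=P_\beta(y\in\gamma),\qquad H(y,z)=\beta\big(P_\beta(y,z\in\gamma)-p(y)p(z)\big).
\]
As a covariance operator, $H$ is nonnegative and trace class. For a bounded nonrandom function $G(\gamma,\gamma')$,
\begin{equation}\label{eqn: replica}
D_zE_{\beta,\beta'}[G]=E_{\beta,\beta'}\big[G\,(\beta\one_\gamma(z)+\beta'\one_{\gamma'}(z))\big]-\big(\beta p(z)+\beta'p'(z)\big)E_{\beta,\beta'}[G].
\end{equation}
We write $|A|_q$ for the $L^q(\mathsf X^2)$ norm of the kernel of an integral operator $A$. For Hilbert-Schmidt operators,
\[
|\tr(AB)|\le\iint|A(y,z)B(z,y)|\,\dd y\,\dd z\le|A|_\infty|B|_1.
\]

On the lattice we use the following finite energy property. Let $Y$ be the quenched probability of a nonrandom event for $(\gamma,\gamma')$. For $W\subset\mathsf X$, let $Y^0$ be its value when the weights in $W$ are set to zero. Then $Y^0$ is independent of these weights, and
\begin{equation}\label{eqn: finite-energy}
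e^{-2\beta_1\sum_{y\in W}|\omega_y|}\,Y^0\le Y\le e^{2\beta_1\sum_{y\in W}|\omega_y|}\,Y^0.
\end{equation}

\subsection{A priori bounds}
Here we consider the O'Connell-Yor polymer. Let $Z_j(s)$ be the partition function from $(1,0)$ to $(j,s)$, let $\tilde Z_j(s)$ be the one from $(j,s)$ to $(n,t)$, and let $Z=Z_n(t)$. Then $p_j(s):=p(j,s)$ and the quenched density $J_j$ of $s_j$ satisfy
\[
p_j=\frac{Z_j\tilde Z_j}{Z},\qquad J_j=\frac{Z_j\tilde Z_{j+1}}{Z},\qquad \dot p_j=J_{j-1}-J_j\quad(2\le j\le n-1).
\]
Let $\Lambda$ be the smallest number, at least $1$, such that at both temperatures and for all $1\le j<n$,
\[
Z_j(s)\le\Lambda Z_{j+1}(s)\ \text{ on }[t/3,t],\qquad \tilde Z_{j+1}(s)\le\Lambda\tilde Z_j(s)\ \text{ on }[0,2t/3].
\]
In particular, $\sum_jJ_j(s)\le\Lambda$ for every $s$.

\begin{lemma}\label{lem: apriori}
For every $q\ge1$ we have $\E\Lambda^q\le C_qn^2$, and hence $\E\Lambda^q\le C_qn^\epsilon$. Moreover,
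\[
\E P_\beta\big(\max_j|I_j|>n^\epsilon\big)\le C/n.
\]
\end{lemma}

\begin{proof}
By Brownian scaling we may take $\beta=1$ and $t$ comparable to $n$. We compare with the stationary polymer, in the manner of \cite{SV}. Extend the Brownian motions to the whole line and add an independent one, $B_0$. Let $Z^\theta_j(s)$ be the integral over $s_0<s$ of $e^{\theta s_0-B_0(s_0)}$ times the partition function from $(1,s_0)$ to $(j,s)$, and let $Z_0^\theta(s)=e^{\theta s-B_0(s)}$. We use the Burke property \cite{OY,SV} in two forms. For fixed $s$, the ratios $Z^\theta_{j-1}(s)/Z^\theta_j(s)$ are independent Gamma$(\theta)$ variables. For fixed $j$, the increments of $\log Z_j^\theta$ are those of a Brownian motion with drift $\theta$.

Let $Z^{\theta,\pm}$ be the contribution of $\pm s_0>0$. Exchanging the tails of two paths that must intersect gives
\begin{equation}\label{eqn: crossing}
\frac{Z_{j-1}(s)}{Z_j(s)}\le\frac{Z^{\theta,+}_{j-1}(s)}{Z^{\theta,+}_j(s)},\qquad
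\frac{Z_j(s)}{Z_j(s+L)}\le\frac{Z^{\theta,-}_j(s)}{Z_j^{\theta,-}(s+L)}\quad(L>0).
\end{equation}
We have $Z^{\theta,-}\le Z^{\theta/2}$ and $Z^{\theta,+}\le Z^{2\theta}$. Also $\E\log Z_j^\theta(s)=\theta s-j\psi_0(\theta)$, where $\psi_0$ is the digamma function. Cram\'er's bound for sums of log-gamma variables therefore gives the following, each with probability at least $1-Ce^{-cn}$ for given $j\le n$ and $s\le t$:
\begin{align}
Z_j^{\theta,+}(s)&\ge\tfrac12Z_j^\theta(s)&&\text{if $s\ge t/3$ and $\theta$ is a large constant},\label{eqn: plus}\\
Z_j^{\theta,-}(s)&\ge\tfrac12Z_j^\theta(s)&&\text{if $j\ge n/2$ and $\theta$ is a small constant}.\label{eqn: minus}
\end{align}

Put $\mu_j=Z_{j-1}/Z_j$ and $\mu_1=0$. By It\^o's formula,
\begin{equation}\label{eqn: ito}
\dd\mu_j=\mu_j(\mu_{j-1}-\mu_j+1)\,\dd s+\mu_j(\dd B_{j-1}-\dd B_j).
\end{equation}
By Young's inequality, the drift of $\mu_j^q$ is at most $\frac q{q+1}(\mu_{j-1}^{q+1}-\mu_j^{q+1})+q^2\mu_j^q$. The drift of $X=\sum_{j\le n}(n+1-j)\mu_j^q$ is thus at most $q^2X-\frac12(X/n^2)^{1+1/q}$. Conditioning on the state at time $1/2$ and using Jensen's inequality, we obtain the crude bound $\E X(s)\le C_qn^{2q+2}$ for $s\ge1$.

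On the event \eqref{eqn: plus}, $\mu_j(s)$ is at most twice a Gamma$(\theta)$ variable, by \eqref{eqn: crossing}. Off this event we use the crude bound and the Cauchy-Schwarz inequality. Hence $\E\mu_j(s)^q\le C_q$ for $s\in[t/3,t]$ and all $q$. By \eqref{eqn: ito} and the Burkholder inequality, the same holds for the supremum over a unit time interval. The reflection $(j,s)\mapsto(n+1-j,t-s)$ handles $\tilde Z$. Summing over $O(n^2)$ levels and intervals gives $\E\Lambda^q\le C_qn^2$. Jensen's inequality with a higher moment improves this to $C_qn^\epsilon$.

Now let $L=n^\epsilon-2$. If $|I_j|>n^\epsilon$, then $I_j\supset[s,s+L]$ for some integer $s\ge1$. The quenched probability of this inclusion is at most
\[
e^{B_j(s+L)-B_j(s)}\,Z_j(s)/Z_j(s+L).
\]
Let $j\ge n/2$. By \eqref{eqn: crossing}, \eqref{eqn: minus} and Gaussian tail bounds, this is at most $2e^{-\theta L/2}$ outside an event of probability $Ce^{-cL}$. The levels $j<n/2$ follow by reflection, and a union bound finishes the proof.
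\end{proof}

\section{Gaussian integration by parts}\label{sec: IBP}
For $v\in\mathbb D^{1,2}(\cH)$, we regard $Dv$ as the operator $h\mapsto D_hv$. The divergence $\delta(v)$ satisfies \cite[Section 1.3]{N}
\begin{equation}\label{eqn: skorokhod}
\E[G\,\delta(v)]=\E\langle DG,v\rangle,\qquad \E[\delta(v)^2]=\E\|v\|^2+\E\tr\big((Dv)^2\big).
\end{equation}

\begin{proposition}\label{prop: main}
Let $\Omega$ be a random linear map into $\cH$, defined and antisymmetric on a subspace that contains $p$ and the range of $H$. Suppose that $v=\Omega p$ belongs to $\mathbb D^{1,2}(\cH)$, and that $\Omega H$ and $T$ are Hilbert-Schmidt operators. Then
\[
\big|\E\langle p',\Omega p\rangle\big|^2\le\sigma^2\,\E\big[\|v\|^2+R\big]
\]
in each of the following cases:
\begin{enumerate}
\item[(i)] $Dv=\Omega H+T$ and $R=2|\tr(\Omega H\,T)|+|\tr(T^2)|$;
\item[(ii)] $Dv=\Omega H+TH$ and $R=\big(2|\Omega H|_\infty+|HT|_\infty\big)|HT|_1$.
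\end{enumerate}
\end{proposition}

\begin{proof}
Let $G=F_{\beta'}-F_\beta$. Since $\langle p,\Omega p\rangle=0$, we have $\langle DG,v\rangle=\langle p',\Omega p\rangle$. By \eqref{eqn: skorokhod} and the Cauchy-Schwarz inequality, it suffices to show that $\tr((Dv)^2)\le R$.

Write $H=\sum_k\lambda_k\,\phi_k\otimes\phi_k$, with $\lambda_k>0$ and $\phi_k$ orthonormal. By antisymmetry,
\begin{equation}\label{eqn: sign}
\tr\big((\Omega H)^2\big)=\sum_{k,l}\lambda_k\lambda_l\langle\phi_k,\Omega\phi_l\rangle\langle\phi_l,\Omega\phi_k\rangle=-\sum_{k,l}\lambda_k\lambda_l\langle\phi_k,\Omega\phi_l\rangle^2\le0.
\end{equation}
This proves (i). For (ii), antisymmetry also gives $H\Omega H=-(\Omega H)^*H$. Hence
\[
\tr(\Omega H\,TH)=-\tr\big((\Omega H)^*HT\big),\qquad \tr\big((TH)^2\big)=\tr\big((HT)^2\big),
\]
and the claim follows.
\end{proof}

\subsection{Application: separations in the bond model}
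Let $S$ be the number of $k<n$ such that $\gamma_k=\gamma'_k$ and $\gamma_{k+1}\ne\gamma'_{k+1}$.

\begin{proposition}\label{prop: bond}
In the bond model, $|\beta-\beta'|\,\E_{\beta,\beta'}[S]\le C\sigma\sqrt n$.
\end{proposition}

\begin{proof}
Write $e\sim g$ if $e$ and $g$ are distinct bonds leaving the same space-time site. For a function $a$ on bonds, define an antisymmetric matrix and a bracket by
\[
(\Omega_ah)_g=\sum_{e\sim g}(a_e-a_g)h_e,\qquad
\cB[a]=\E\langle p',\Omega_ap\rangle=\E\sum_{e\sim g}a_e(p_ep'_g-p_gp'_e).
\]
The last sum is over ordered pairs. No path contains both $e$ and $g$, so \eqref{eqn: replica} gives
\[
D_e(p_ep'_g-p_gp'_e)=\beta p_ep'_g-\beta'p_gp'_e-(\beta p_e+\beta'p'_e)(p_ep'_g-p_gp'_e).
\]
Both $\sum_{e\sim g}p_ep'_g$ and $\sum_{e\sim g}p_gp'_e$ equal $E_{\beta,\beta'}[S]$. Integrating by parts, we obtain the exact formula
\begin{equation}\label{eqn: bond-identity}
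(\beta-\beta')\,\E_{\beta,\beta'}[S]=\cB[\omega]+\beta\cB[p]+\beta'\cB[p'].
\end{equation}
We bound each bracket by $C\sigma\sqrt n$. Define $Ta=\Omega_ap$, so that $T\one_e=\sum_{g\sim e}(p_e\one_g-p_g\one_e)$.

For $a=\omega$ we are in case (i) of Proposition \ref{prop: main}. The matrix $T$ only connects bonds leaving the same site, and $|H|_\infty\le\beta$. Therefore
\[
\|v\|^2+R\le C\sum_{e\sim g}p_e(1+\omega_e^2+\omega_g^2).
\]
By \eqref{eqn: finite-energy}, the expectation is at most $C\sum_e\E p_e=Cn$.

For $a=p$ we are in case (ii), with $\|v\|^2\le Cn$ and $|\Omega_pH|_\infty+|HT|_\infty\le C$. Moreover,
\[
(HT)(z,e)=\beta\sum_{g\sim e}p_ep_g\big(P_\beta(z\in\gamma\mid g\in\gamma)-P_\beta(z\in\gamma\mid e\in\gamma)\big).
\]
The measure $P_\beta$ is Markovian. Paths conditioned to use $e$ and $g$ can thus be coupled to agree before these bonds, to run independently until they meet again, and to agree afterwards. Consequently $|HT|_1$ is at most $2\beta$ times the expected total length of the excursions of two independent samples from $P_\beta$ away from each other. The excursions are disjoint, so $|HT|_1\le2\beta n$.

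The bound on $\cB[p']$ follows by exchanging $\beta$ and $\beta'$, which only changes the sign of the bracket.
\end{proof}

\section{A formula for the number of meetings}\label{sec: formula}
We return to the O'Connell-Yor polymer. Let $N$ be the number of levels $j$ with $I_j\cap I'_j\neq\emptyset$. In Sections \ref{sec: formula} and \ref{sec: estimates}, sums over $j$ run from $2$ to $n-1$.

For a function $a=(a_j(s))$ that is $C^1$ in $s$, let
\[
(\Omega_ah)_j=2a_j\dot h_j+\dot a_jh_j\qquad(2\le j\le n-1)
\]
on $[0,t]$, and let $\Omega_ah=0$ elsewhere. Consider functions whose components $h_2,\dots,h_{n-1}$ are Lipschitz on $[0,t]$ and vanish at $0$ and $t$. They include $p$, $p'$ and the range of $H$. On such functions,
\begin{equation}\label{eqn: form}
\langle g,\Omega_ah\rangle=\sum_j\int_0^ta_j\,(\dot h_jg_j-h_j\dot g_j)\,\dd s,
\end{equation}
so $\Omega_a$ is antisymmetric. Put $\cB[a]=\E\langle p',\Omega_ap\rangle$. The density $\dot p_jp'_j-p_j\dot p'_j$ is the quenched mean of the signed measure
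\[
\nu_j=\one_{I'_j}(\delta_{s_{j-1}}-\delta_{s_j})-\one_{I_j}(\delta_{s'_{j-1}}-\delta_{s'_j}).
\]
Hence $\cB[a]=\sum_j\E_{\beta,\beta'}\int a_j\,\dd\nu_j$.

The choice $a=\omega$ in \eqref{eqn: bond-identity} is too singular in continuous time, so we smooth it. For $f\in C_c^\infty(0,1)$, let
\[
(\Phi h)_j(s)=\int f(r-s)h_j(r)\,\dd r,\qquad(\Phi\omega)_j(s)=\int f(r-s)\,\dd B_j(r),\qquad 0\le s\le t.
\]
For $0<r<1$, define
\begin{equation}\label{eqn: Psi}
\Psi(r)=\sum_j\E_{\beta,\beta'}\int\big(\beta\one_{I_j}(s+r)+\beta'\one_{I'_j}(s+r)\big)\,\nu_j(\dd s).
\end{equation}

\begin{lemma}\label{lem: identity}
We have
\begin{align}
\int_0^1f(r)\Psi(r)\,\dd r&=\cB[\Phi\omega]+\beta\cB[\Phi p]+\beta'\cB[\Phi p'],\label{eqn: id1}\\
\Psi(0+)&=\tfrac12(\beta-\beta')\,\E_{\beta,\beta'}[N]+\tfrac34(\beta+\beta')\,\cB[1]+O(1).\label{eqn: id2}
\end{align}
\end{lemma}

\begin{proof}
For fixed paths, $\int(\Phi\omega)_j\,\dd\nu_j$ is a linear functional of $\omega$. Integration by parts and \eqref{eqn: replica} give \eqref{eqn: id1}.

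Let $M$, $S$, $M'$ and $S'$ count the levels $2\le j\le n-1$ for which, respectively,
\[
s_{j-1}\in I'_j,\qquad s_j\in I'_j,\qquad s'_{j-1}\in I_j,\qquad s'_j\in I_j.
\]
These are the transitions $-1\to0$, $0\to1$, $1\to0$ and $0\to-1$ of $\gamma-\gamma'$. This difference starts and ends at zero, so $|S-M'|\le1$ and $|S'-M|\le1$. Also $N=M+M'+2$. Reading off the atoms of $\nu_j$, we find
\[
\cB[1]=\E_{\beta,\beta'}[M-S-M'+S'],\qquad
\Psi(0+)=\E_{\beta,\beta'}\big[(\beta+\beta')(M-M')-\beta'S+\beta S'\big].
\]
Eliminating $S$ and $S'$ gives \eqref{eqn: id2}.
\end{proof}

To recover $\Psi(0+)$ from averages of $\Psi$, we need smoothness. In the next lemma it matters only that the power of $n$ does not depend on $m$.

\begin{lemma}\label{lem: smooth}
Write $\Psi=\Psi_1+\Psi_2$, where $\Psi_1$ is the contribution of $s<t-1$ to \eqref{eqn: Psi}. Then $|\Psi_2|\le Cn^\epsilon$. The function $\Psi_1$ is smooth on $(0,1)$, and $|\Psi_1^{(m)}|\le C_mn^5$ for every $m$.
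\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem: apriori}, since the total jump density is at most $\Lambda$ at each temperature.

For $i\le k$, a \emph{pin} $(i,k)$ at time $u$ is the constraint
\[
s_{i-1}<u<s_k,\qquad s_i=\dots=s_{k-1}=u.
\]
Thus the pin $(i,i)$ says that the path is on level $i$. Pinned partition functions are defined by integrating over the jump times that remain free.

Fix $s<t-1$, and let $u\in(s,s+1)$. Consider finitely many paths $\gamma^l$, with inverse temperatures $b_l\in\{\beta,\beta'\}$. Give each a pin $(i_l,k_l)$ at time $u$, and possibly also a pin $(i,k)$ with $k-i\le1$ at time $s$. Let $X_l(u)$ be the pinned partition function divided by $Z_{n,t}(b_l)$. We call $G(u)=\E\prod_lX_l(u)$ a \emph{pinned correlation}.

For each $j$ and $s$, the density in $s$ of the $j$-th term of \eqref{eqn: Psi} is a combination of at most $Cn$ pinned correlations of two paths, evaluated at $u=s+r$. The factor $n$ comes from summing over the level at time $u$ of the path that is not constrained there. It therefore suffices to prove $|G^{(m)}|\le C_mn^2$.

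We first bound $G$ itself. If $u\le2t/3$, use $\tilde Z_{j+1}\le\Lambda\tilde Z_j$ to remove the pin at $u$, and then the pin at $s$. Otherwise $s\ge t/3$, and we use $Z_j\le\Lambda Z_{j+1}$ to remove the pin at $s$, and then the pin at $u$. In both cases $X_l\le\Lambda^{k_l-i_l+1}$. By Lemma \ref{lem: apriori}, $G\le Cn^2$, where $C$ depends only on $\sum_l(k_l-i_l+1)$.

Next we differentiate. Let $h=\sum_lb_l\one_{\gamma^l}$. By the Cameron-Martin theorem, $G(u)$ is the integral, over the free jump times, of
\[
\rho=e^{\|h\|^2/2}\;\E\prod_lZ_{n,t}(b_l;\omega+h)^{-1}.
\]
The domain of integration depends on $u$ through the inequalities $s_{i_l-1}<u<s_{k_l}$. The resulting boundary terms are, up to sign, pinned correlations in which $(i_l,k_l)$ is replaced by $(i_l-1,k_l)$ or by $(i_l,k_l+1)$.

Inside the domain, put $h^-=\sum_lb_l\one_{\{i_l\}}$ and $h^+=\sum_lb_l\one_{\{k_l\}}$, viewed as vectors indexed by the levels. Then
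\[
\partial_u\|h\|^2=|h^-|^2-|h^+|^2,\qquad
\partial_u\log Z_{n,t}(b;\omega+h)=b\sum_i(h^-_i-h^+_i)\,P_b^{\omega+h}(\gamma(u)=i).
\]
Both derivatives are bounded, which justifies differentiating under the integral. The first contributes a constant multiple of $G$. After the Cameron-Martin shift is undone, the second contributes pinned correlations with one more path. This path has a pin $(i,i)$ at $u$, where $i$ is one of the $i_l$ or $k_l$.

So $\dd G/\dd u$ is a linear combination of pinned correlations. The number of terms and their coefficients are bounded in terms of the number of paths, and $\sum_l(k_l-i_l+1)$ grows by at most one. Induction on $m$ completes the proof.
\end{proof}

\section{Estimates for the brackets: Proof of Theorem \ref{thm: OY}}\label{sec: estimates}

\subsection{The excursion bound}
For $y=(j,s)$ with $2\le j\le n-1$ and $0<s<t$, let
\[
Q(z,y)=\dot p_j(s)H(z,y)-p_j(s)\,\partial_sH(z,y),
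\]
and let $Q(z,y)=0$ for all other $y$.

\begin{lemma}\label{lem: excursion}
Almost surely, $|Q|_\infty\le C\Lambda$ and $|Q|_1\le4\beta t$.
\end{lemma}

\begin{proof}
Let $\pi_y(z)=P_\beta(z\in\gamma\mid\gamma(s)=j)$. Let $\pi^{\rm in}_y(z)$ and $\pi_y^{\rm out}(z)$ be the probabilities of the same event given $s_{j-1}=s$ and $s_j=s$, respectively. Then
\[
\partial_sP_\beta(z,y\in\gamma)=J_{j-1}(s)\pi^{\rm in}_y(z)-J_j(s)\pi_y^{\rm out}(z).
\]
The terms containing $p(z)$ cancel in $Q$, and we obtain
\[
Q(\cdot,y)=\beta p_jJ_{j-1}\,(\pi_y-\pi_y^{\rm in})-\beta p_jJ_j\,(\pi_y-\pi_y^{\rm out}).
\]
This gives the first bound.

By the Markov property, $\pi_y$ and $\pi_y^{\rm out}$ agree before time $s$. After time $s$ they describe paths started from $(j,s)$ and $(j+1,s)$. Let $\tau_j(s)$ be the quenched mean time that two such paths, run independently, take to meet. Coupling them from that moment on gives
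\[
\int|\pi_y(z)-\pi_y^{\rm out}(z)|\,\dd z\le2\tau_j(s).
\]
Now take two independent samples from $P_\beta$. The product $p_j(s)J_j(s)$ is the density of the event that the first leaves level $j$ at time $s$ while the second is on that level. Hence $\sum_j\int p_jJ_j\tau_j\,\dd s$ is the mean total length of a family of disjoint excursions, and is at most $t$. The term with $\pi^{\rm in}_y$ is treated in the same way, with time reversed.
\end{proof}

\begin{lemma}\label{lem: brackets}
If $\|f\|_{C^2}\le1$, then
\[
|\cB[1]|+|\cB[\Phi\omega]|+|\cB[\Phi p]|+|\cB[\Phi p']|\le Cn^{1/2+\epsilon}\sigma.
\]
\end{lemma}

\begin{proof}
By the symmetry between $\beta$ and $\beta'$, it suffices to treat $a\in\{1,\Phi\omega,\Phi p\}$. Let
\[
A=1+\max_j\sup_{s\le t}\big(|a_j(s)|+|\dot a_j(s)|\big).
\]
For $a=1$ and $a=\Phi p$ we have $A\le C$. For $a=\Phi\omega$ we have $A\le C(1+\max_j\sup_{|r-s|\le1}|B_j(r)-B_j(s)|)$. In all cases $\E A^q\le C_qn^\epsilon$.

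Since $|D_zJ_j|\le\beta J_j\le\beta\Lambda$, the field $v=\Omega_ap$ belongs to $\mathbb D^{1,2}(\cH)$. Using $\int J_j=1$ and $|\partial_sH|\le C\Lambda$, we get
\[
\|v\|^2\le CA^2\Lambda n,\qquad|\Omega_aH|_\infty\le CA\Lambda.
\]
Let $Th=\Omega_{\Phi h}\,p$. Its kernel vanishes between different levels, and
\[
T\big((j,s),(j,r)\big)=2\dot p_j(s)f(r-s)-p_j(s)\dot f(r-s).
\]
Thus $|T|_\infty\le C\Lambda$ and $|T|_1\le Cn$. We now apply Proposition \ref{prop: main}.
\begin{itemize}
\item If $a=1$, then $Dv=\Omega_aH$ and $R=0$.
\item If $a=\Phi\omega$, then $Dv=\Omega_aH+T$ and $R\le CA\Lambda n$.
\item If $a=\Phi p$, then $Dv=\Omega_aH+TH$. By \eqref{eqn: form}, $HT=Q\Phi$. Convolution with $f$ does not increase $|\cdot|_1$ or $|\cdot|_\infty$, so Lemma \ref{lem: excursion} gives $R\le C\Lambda n$.
\end{itemize}
In each case $\E[\|v\|^2+R]\le Cn^{1+\epsilon}$ by Lemma \ref{lem: apriori}.
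\end{proof}

\subsection{Finishing the argument}
\begin{proof}[Proof of Theorem \ref{thm: OY}]
Let $0<\epsilon<1$, and fix an integer $m\ge5/\epsilon$. Choose $f_0\in C_c^\infty(0,1)$ with $\int f_0=1$ and $\int r^if_0(r)\,\dd r=0$ for $1\le i<m$. Set $f(r)=n^\epsilon f_0(n^\epsilon r)$. Taylor's formula and Lemma \ref{lem: smooth} give
\[
\Big|\Psi(0+)-\int f\Psi\Big|\le Cn^{5-m\epsilon}+Cn^\epsilon\le Cn^\epsilon.
\]
The brackets in \eqref{eqn: id1} are linear in $f$, and $\|f\|_{C^2}\le Cn^{3\epsilon}$. Lemmas \ref{lem: identity} and \ref{lem: brackets} therefore yield
\[
|\beta-\beta'|\,\E_{\beta,\beta'}[N]\le Cn^{1/2+4\epsilon}\sigma+Cn^\epsilon.
\]
The variable $Z_{n,t}(\beta)$ has the law of $\beta^{-2(n-1)}Z_{n,\beta^2t}(1)$, so Proposition \ref{prop: LS} gives $\sigma\le Cn^{1/3}$.

Finally, $\cO\le t$ and $\cO\le N\max_j|I_j|$. By Lemma \ref{lem: apriori},
\[
\E_{\beta,\beta'}[\cO]\le n^\epsilon\,\E_{\beta,\beta'}[N]+C\le\frac{Cn^{5/6+5\epsilon}}{|\beta-\beta'|}.
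\]
Replacing $\epsilon$ by $\epsilon/5$ proves the theorem.
\end{proof}

\section{Lattice polymers: Proof of Theorem \ref{thm: lattice}}\label{sec: lattice}
The three lemmas below hold for both the site model and the bond model. We write $\mathbf e_1,\dots,\mathbf e_d$ for the unit vectors of $\Z^d$.

\subsection{Sublinear variance}
For the site model, the next bound is contained in the work of Alexander and Zygouras \cite{AZ}. We include a proof that covers both models. It uses the averaging argument of Benjamini, Kalai and Schramm \cite{BKS}.

\begin{lemma}\label{lem: BKS}
$\Var(\log Z_n)\le Cn/\log n$. In particular, $\sigma^2\le Cn/\log n$.
\end{lemma}

\begin{proof}
Let $m=\lfloor n^{1/4}\rfloor$. For each of the $m+1$ points $x\in\{-m,-m+2,\dots,m\}\mathbf e_1$, let $G_x$ be the log partition function from $(m,x)$ to time $n$. Fix a path from the origin to $(m,x)$, with energy $\cE_x$.

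The variable $Y=\log Z_n-G_x-\beta\cE_x$ is nonnegative. Jensen's inequality gives $\E Y\le Cm$, and Gaussian concentration gives $\E Y^4\le Cn^2$. Hence $\E Y^2\le(\E Y)^{2/3}(\E Y^4)^{1/3}\le Cn^{5/6}$. It is therefore enough to bound the variance of the average $G$ of the $G_x$.

Let $g_y=\beta^{-1}D_yG$. Then $0\le g_y\le1$ and $\sum_yg_y\le n$. By translation invariance, $\E g_y\le1/(m+1)$. Hypercontractivity of the Ornstein-Uhlenbeck semigroup $U_s$ gives $\|U_sg_y\|_2^2\le(\E g_y)^{1+\tanh s}$. Thus
\[
\Var(G)=2\beta^2\int_0^\infty e^{-2s}\sum_y\|U_sg_y\|_2^2\,\dd s\le2\beta^2n\int_0^\infty e^{-2s}m^{-\tanh s}\,\dd s\le\frac{Cn}{\log n}.\qedhere
\]
\end{proof}

\subsection{Local modifications of the paths}
Fix a large integer $K$, and divide time into $\lfloor n/K\rfloor$ \emph{blocks} of $K$ steps and a remainder. Call a block \emph{rigid} for $\gamma$ if no two of the steps of $\gamma$ in it are opposite. Let $V$ be the number of rigid blocks, and put $\varepsilon_K=\sqrt{(\log K)/K}$.

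\begin{lemma}\label{lem: rigid}
$K\,\E E_\beta[V]\le C\varepsilon_Kn+CK$, where $E_\beta$ is the expectation under $P_\beta$ and $C$ does not depend on $K$.
\end{lemma}

\begin{proof}
Let $Z_K^+$ be the partition function of paths of length $K$ with all steps in $\{\mathbf e_1,\dots,\mathbf e_d\}$. For $A\subset\{1,\dots,K\}$ with $|A|=m$, let $Z^A$ be the contribution of paths that step by $-\mathbf e_1$ at the times in $A$ and within this set at all other times. By Jensen's inequality, dropping the weights collected at times in $A$ lowers $\E\log Z^A$. Thus
\[
\E\log Z^A\ge\E\log Z^+_{K-m}\ge\E\log Z_K^+-C_0m.
\]
Since $Z_K\ge\sum_AZ^A$, we get $\E\log Z_K\ge\E\log Z_K^++m\log(K/m)-C_0m$. Taking $m=\lfloor e^{-C_0-1}K\rfloor$ shows that
\[
\E\log Z_K\ge\E\log Z_K^++\lambda K
\]
for a constant $\lambda>0$ and all large $K$.

Let $\hat Z_n=\sum_\gamma e^{\beta\cE(\gamma)+\lambda KV}$. Then $\hat Z_K$ is at most $Z_K$ plus $2^d$ terms with the law of $e^{\lambda K}Z_K^+$. The logarithm of each term has mean at most $\E\log Z_K$ and variance at most $\beta^2K$. Hence $\E\log\hat Z_K\le\E\log Z_K+C\sqrt K$.

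We now use a fractional moment bound, as in \cite{CV}, with exponent $\theta=\varepsilon_K$. Summing over the positions of the path at the ends of the blocks, and then applying Gaussian concentration, we find
\begin{align*}
\E\log\hat Z_n\le\frac1\theta\log\E\hat Z_n^\theta&\le\Big\lfloor\frac nK\Big\rfloor\frac1\theta\log\big((2K+1)^d\,\E\hat Z_K^\theta\big)+CK\\
&\le\Big\lfloor\frac nK\Big\rfloor\big(\E\log Z_K+CK\varepsilon_K\big)+CK.
\end{align*}
By superadditivity, $\E\log Z_n\ge\lfloor n/K\rfloor\,\E\log Z_K$. The lemma follows, since $\lambda KE_\beta[V]\le\log\hat Z_n-\log Z_n$.
\end{proof}

For a site $z=(k,x)$ with $1\le k\le n-2$, put
\[
z^\pm=(k+1,x\pm\mathbf e_1),\qquad \hat z=(k+2,x).
\]
Let $\tilde S$ be the number of such $z$ for which $\gamma$ visits $z,z^-,\hat z$ and $\gamma'$ visits $z,z^+,\hat z$.

\begin{lemma}\label{lem: surgery}
$\E_{\beta,\beta'}[\cO]\le C_K\,\E_{\beta,\beta'}[\tilde S]+C\varepsilon_Kn+CK$.
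\end{lemma}

\begin{proof}
Suppose that $\gamma_k=\gamma'_k$, and that the first block starting at or after time $k$ exists and is rigid for neither path. Delete from each path a pair of opposite steps in this block. At time $k$, insert the steps $-\mathbf e_1,\mathbf e_1$ into $\gamma$ and the steps $\mathbf e_1,-\mathbf e_1$ into $\gamma'$. The new pair contributes to $\tilde S$ at time $k$.

The paths change only during $[k,k+2K]$, so the map is at most $C_K$-to-one. Let $W$ be the set of weights on the old and new segments. When these weights vanish, the old and new pairs have the same quenched probability. By \eqref{eqn: finite-energy}, their annealed probabilities are within a factor $C_K$ of each other. Lemma \ref{lem: rigid} bounds the mean number of remaining times $k$.
\end{proof}

\subsection{Finishing the argument}
\begin{proof}[Proof of Theorem \ref{thm: lattice} for the bond model]
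Since $\tilde S\le S$, Proposition \ref{prop: bond} and Lemma \ref{lem: surgery} give
\[
\frac1n\E_{\beta,\beta'}[\cO]\le\frac{C_K\,\sigma}{|\beta-\beta'|\sqrt n}+C\varepsilon_K+\frac{CK}n.
\]
Letting $n\to\infty$ and then $K\to\infty$, and using Lemma \ref{lem: BKS}, proves (a) and (b).

For (c), let $\beta'\to\beta$ with $n$ fixed. Then $\sigma/|\beta-\beta'|$ converges to $\beta^{-2}$ times the standard deviation of the entropy. It remains to choose $K$ so that $C\varepsilon_K$ is less than half of $\liminf n^{-1}\E_{\beta,\beta}[\cO]$. This limit is positive for $\beta>\sqrt{2\log(2d)}$, because integration by parts gives
\[
\beta\big(n-\E_{\beta,\beta}[\cO]\big)\le\E E_\beta[\cE]\le\E\max_\gamma\cE(\gamma)\le n\sqrt{2\log(2d)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: lattice} for the site model]
Fix $\beta>\beta'$. By Lemma \ref{lem: surgery}, it suffices to show that $\E_{\beta,\beta'}[\tilde S]=o(n)$. In place of \eqref{eqn: bond-identity}, we use a bracket supported on environments in which its sign is essentially determined.

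For $z=(k,x)$, let $W_z$ be the set of sites at times $k$ and $k+2$ that are adjacent to $z^+$ or $z^-$, other than $z$ and $\hat z$. Let $\varphi\ge0$ be a nonzero smooth function supported in $[-1,1]$. For $A\ge1$, put
\[
a_z=\varphi(\omega_{z^+}-3)\,\varphi(\omega_{z^-})\prod_{w\in W_z}\varphi(\omega_w+A),\qquad\bar a=\E a_z>0.
\]
Define the antisymmetric matrix $\Omega h=\sum_za_z(h_{z^+}\one_{z^-}-h_{z^-}\one_{z^+})$. Each $a_z$ depends on boundedly many weights and has bounded derivatives. So case (i) of Proposition \ref{prop: main} applies, with $|\Omega H|_\infty+|T|_\infty\le C$ and $\|v\|^2+|T|_1\le Cn$. We obtain
\begin{equation}\label{eqn: site-bracket}
\sum_z\E\big[a_z\,(p_{z^+}p'_{z^-}-p_{z^-}p'_{z^+})\big]\le C\sigma\sqrt n.
\end{equation}

Let $q_z^\pm=P_\beta(z,z^\pm,\hat z\in\gamma)$ and $\pi_z=P_\beta(\gamma\cap W_z\ne\emptyset)$. Then $q_z^\pm\le p_{z^\pm}\le q_z^\pm+\pi_z$. Also $q_z^+=e^{\beta\Delta}q_z^-$, where $\Delta=\omega_{z^+}-\omega_{z^-}$. On the support of $a_z$ we have $\Delta\ge1$, and therefore
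\begin{equation}\label{eqn: site-sign}
p_{z^+}p'_{z^-}-p_{z^-}p'_{z^+}\ge(\beta-\beta')\,q_z^-q_z'^{+}-\pi_z-\pi'_z.
\end{equation}
Below, a superscript $0$ means that the weights in $W_z\cup\{z^+,z^-\}$ are set to zero. The paths counted by $q_z^\pm$ avoid $W_z$, so lowering the weights there only increases $q_z^\pm$. Hence $q_z^-q_z'^+\ge c\,(q_z^-q_z'^+)^0$ on the support of $a_z$. By \eqref{eqn: finite-energy},
\begin{equation}\label{eqn: site-main}
\sum_z\E[a_zq_z^-q_z'^+]\ge c\,\bar a\,\E_{\beta,\beta'}[\tilde S],
\end{equation}
with $c$ independent of $A$.

It remains to bound the terms $\pi_z$. On the support of $a_z$,
\begin{equation}\label{eqn: barrier}
\pi_z\le Ce^{-\beta A}\,\frac{\pi_z^0}{1-\pi_z^0}.
\end{equation}
Call $\gamma$ \emph{flexible} at $k$ if the four blocks preceding the interval $[k,k+2]$ and the four blocks following it exist and are not rigid. Let $r_z$ be the quenched probability that $\gamma$ meets $W_z$ and is not flexible at $k$.

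Given a flexible path that meets $W_z$, replace a pair of opposite steps by $\mathbf e_1,\mathbf e_1$ in each of the four earlier blocks, and by $-\mathbf e_1,-\mathbf e_1$ in each of the four later ones. This translates the path by $8\mathbf e_1$ during $[k,k+2]$, so the new path avoids $W_z$. It follows that
\[
\pi_z^0-r_z^0\le X_z(1-\pi_z^0),\qquad X_z=C_K\exp\Big(\beta_1\sum_y|\omega_y|\Big),
\]
where $y$ runs over the sites outside $W_z\cup\{z^+,z^-\}$ within distance $CK$ of $z$.

If $r_z^0\ge1/4$, then $\pi_z\le4r_z^0$. Otherwise $(1+X_z)(1-\pi_z^0)\ge3/4$, and we use \eqref{eqn: barrier}. In both cases, on the support of $a_z$,
\[
\pi_z\le4r_z^0+Ce^{-\beta A}(1+X_z)\,\pi_z^0.
\]
The right side is independent of $a_z$. By \eqref{eqn: finite-energy}, $\E r_z^0\le C\E r_z$ and $\E[(1+X_z)\pi_z^0]\le C_K\E\pi_z$. At each time $k$, a path meets boundedly many of the sets $W_z$. So $\sum_z\pi_z\le Cn$, and Lemma \ref{lem: rigid} bounds $\sum_z\E r_z$. Therefore
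\[
\sum_z\E[a_z\pi_z]\le\bar a\big(C\varepsilon_Kn+CK+C_Ke^{-\beta_0A}n\big).
\]
The same bound holds for $\pi'_z$. Combining this with \eqref{eqn: site-bracket}, \eqref{eqn: site-sign} and \eqref{eqn: site-main} gives
\[
c(\beta-\beta')\,\frac{\E_{\beta,\beta'}[\tilde S]}n\le\frac{C\sigma}{\bar a\sqrt n}+C\varepsilon_K+\frac{CK}n+C_Ke^{-\beta_0A}.
\]
Let $n\to\infty$, using Lemma \ref{lem: BKS}, then $A\to\infty$, and finally $K\to\infty$.
\end{proof}

\end{document}
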